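\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ALG}{\mathsf{ALG}}
\DeclareMathOperator{\GS}{GS}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{The Query Complexity of Crossing the Threshold Energy\\ in Spherical Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

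\begin{abstract}
We determine how much an algorithm must learn about the pure spherical $p$-spin Hamiltonian in dimension $N$ in order to find a point above the \emph{threshold energy} $E_\infty=2\sqrt{(p-1)/p}$, where all known efficient algorithms stop. The algorithm may take arbitrary adaptive linear measurements of the disorder, has unlimited computing power, and need not be stable in any sense. For every $p\ge3$ we show that $\Theta(N^{\min\{p,5\}})$ measurements are necessary and sufficient to exceed $E_\infty$ by a small constant. For all $p\ge5$, the number of gradient evaluations needed to reach a given energy therefore jumps from $O(1)$ to $\Theta(N^4)$ as the energy crosses $E_\infty$. The upper bound $O(N^5)$ holds for every mixed model without external field whose algorithmic threshold lies below its ground state energy. The lower bound rests on a way of keeping the posterior law of the output exactly sub-Gaussian, at an information cost that is paid for by the decrease of the mean squared error.
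\end{abstract}

\section{Introduction}
In many random optimization problems, very different algorithms stop at the same value, and that value is strictly below the optimum. The standard example is the pure spherical $p$-spin model, in which one maximizes
\begin{equation}\label{eq:pure}
H(x)=\frac1{\sqrt N}\ip{G}{x^{\otimes p}}
\end{equation}
over unit vectors $x\in\RR^N$, where $G\in(\RR^N)^{\otimes p}$ has independent standard Gaussian entries. For $p\ge3$, the limit of the maximum is strictly larger than the threshold energy $E_\infty=2\sqrt{(p-1)/p}$ \cite{ABC13,CS17}. Relaxation dynamics were predicted to stall at $E_\infty$ in \cite{CK93}, and this is now a theorem for low-temperature Langevin dynamics on dimension-free time scales \cite{Sel24}. Hessian ascent \cite{Sub21} and incremental message passing \cite{Mon19,AMS21} reach the same value.

It is conjectured that no efficient algorithm does better. The main rigorous evidence concerns algorithms that are \emph{stable} under perturbations of $G$, such as Lipschitz maps and low-degree polynomials \cite{GJW24,HS23,HS25a,HS25b}. Stability is a real restriction. The Lipschitz constant of an iterative method can grow exponentially with the number of steps, and restarts, accept--reject steps and selection among candidates are discontinuous. These results thus leave open whether a general method can pass $E_\infty$ after, say, $N$ evaluations of the gradient. In convex optimization such questions are answered by oracle complexity, which counts accesses to the objective and allows arbitrary computation between them. The problem we solve is to determine the oracle complexity of crossing $E_\infty$.

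\subsection{Contribution}
We allow an algorithm to measure any linear functional of $G$, exactly and adaptively. A value of $H$ is one such measurement, a gradient is $N$ of them, and a Hessian is at most $N^2$. Our results are as follows.
\begin{itemize}
\item With $o(N^{\min\{p,5\}})$ measurements, the probability of exceeding $E_\infty$ by a constant is exponentially small. For $p\ge5$ this covers any method that sees $H$ through $o(N^4)$ gradients or $o(N^5)$ values, including discrete-time Langevin dynamics, simulated annealing and parallel tempering with arbitrary schedules.
\item The bound is attained: $O(N^{\min\{p,5\}})$ values of $H$, or $O(N^{\min\{p,5\}-1})$ gradients, suffice to exceed $E_\infty$ by a constant. The exponent stops growing at $5$, although the input has $N^p$ entries.
\item The same algorithm crosses the algorithmic threshold of every mixed model without external field in which that threshold can be crossed at all.
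\end{itemize}
The algorithm in the last two items takes exponential time. Our results settle the black-box form of the conjecture above, and do not address polynomial-time algorithms that read all of $G$.

The number $5$ comes from a competition between two effects. We show that $o(N^{r+1})$ measurements are worth no more than the derivatives of order at most $r$ at boundedly many points. Optimizing a step of squared length $\Delta$ by brute force gains order $\Delta^5$ over Hessian ascent, while not knowing the derivatives of order above $r$ during that step loses order $\Delta^{r+1}$. For $r=5$ the gain wins. For $r=4$ the two are of the same order, and we prove that the loss wins for every $p\ge5$ and every step length.

The proofs of two propositions and two standard lemmas are given in the appendix.

\subsection{Comparison with previous work}

\paragraph{\cite{HS25a} and \cite{HS23}}
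Huang and Sellke identified the algorithmic threshold and proved, through the branching overlap gap property, that algorithms with a dimension-free Lipschitz constant cannot exceed it. Their algorithms may read the whole input, whereas ours may be discontinuous, so neither class contains the other. For gradient methods, their theorem applies to a bounded number of steps and ours to $o(N^4)$ steps when $p\ge5$. Proposition~\ref{prop:uniform} uses the uniform concentration obtained by averaging over many orthogonal directions. This device is due to Subag \cite{Sub24} and was applied to algorithmic hardness in \cite{HS23}.

\paragraph{\cite{ZS26} and \cite{SAR18}}
The closest result is that of Zhang and Sun, who show for the binary perceptron that $o(N^2)$ adaptive linear measurements achieve the same capacity as approximately Lipschitz algorithms. There the input is a matrix, crossing the threshold costs a constant fraction of it, and the proof simulates scalar measurements by matrix--vector products. In our problem the cost is a vanishing fraction of the input for $p\ge6$, and the analysis has to account for exhaustive search over cubic and quartic polynomials. For $p=2$, where there is no gap to cross, query lower bounds for finding a top eigenvector were proved in \cite{SAR18}.

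\paragraph{\cite{Eld20}, \cite{AM22} and \cite{NZ20}}
Eldan, and later El Alaoui and Montanari, decompose a measure at small information cost into pieces whose covariance is small on average. Revealing part of the output in order to control its covariance also appears in \cite{ZS26}. We need higher moments of every piece, and obtain them from the classical optimality conditions of rate--distortion theory \cite{Csi74}. The technique of combining an information--MMSE balance with a conditional second moment bound in terms of overlaps is used by Niles-Weed and Zadik for planted Gaussian models, building on \cite{BMV18}. Here it is applied to the output of the algorithm.

\section{Main Results}

\subsection{General framework: spherical models and linear queries}
Let $\xi(q)=\sum_{i=2}^p\gamma_i^2q^i$ with $\gamma_p\ne0$. The associated Hamiltonian is
\[
H(x)=\frac1{\sqrt N}\sum_{i=2}^p\gamma_i\ip{G^{(i)}}{x^{\otimes i}},\qquad \E H(x)H(y)=\frac{\xi(\ip xy)}N,
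\]
where the $G^{(i)}$ are independent standard Gaussian tensors. Its algorithmic threshold is
\[
\ALG(\xi)=\int_0^1\sqrt{\xi''(q)}\dd q .
\]
The pure model \eqref{eq:pure} has $\xi(q)=q^p$ and $\ALG(\xi)=E_\infty$. Throughout, $\xi$ is fixed and $N\to\infty$. We write $|\cdot|$ for the Euclidean norm of vectors and tensors, and $P_V$ for the orthogonal projection onto a subspace $V\subset\RR^N$.

\begin{definition}
An \emph{algorithm with $k$ linear queries} for the pure model chooses tensors $A_1,\dots,A_k$ in turn and receives the numbers $\ip G{A_t}$. It then outputs a point $x$ with $|x|\le1$. Each query, and the output, is a measurable function of the earlier answers and of a random seed independent of $G$.
\end{definition}

We use one result from spin glass theory, the zero-temperature Crisanti--Sommers formula \cite{CS17,JT17}. Let $\zeta$ be a polynomial with nonnegative coefficients and $\zeta(0)=0$. Consider the centered Gaussian field with covariance $\zeta(\ip w{w'})/N$ on the sphere $|w|^2=\Delta$ of a space of dimension $N-O(1)$. Its maximum converges in $L^1$ to
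\begin{equation}\label{eq:GS}
\GS(\zeta,\Delta)=\frac12\inf_\ell\left\{\zeta'(0)\ell(0)+\int_0^\Delta\Big(\zeta''(s)\ell(s)+\frac1{\ell(s)}\Big)\dd s\right\},
\end{equation}
where $\ell$ ranges over positive, nonincreasing, concave functions on $[0,\Delta]$. The cited statements have $\Delta=1$ and a deterministic external field; the form above follows by scaling and rotational invariance. We set $\GS(\zeta,0)=0$.

\subsection{Main results: matching lower and upper bounds}
Our first result is the lower bound.

\begin{theorem}\label{thm:lower}
Consider the pure model with $p\ge3$, and let $d=\min\{p,5\}$. For every $\ep>0$ there is $\delta>0$ such that, for all large $N$, the output of any algorithm with at most $\delta N^d$ linear queries satisfies
\[
\Pr[H(x)\ge E_\infty+\ep]\le e^{-\delta N}.
\]
\end{theorem}

The proof is in Section~\ref{sec:lower}. Our second result, proved in Section~\ref{sec:upper}, shows that the exponent cannot be raised, in this or any other mixture.

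\begin{theorem}\label{thm:upper}
Let $\xi$ have degree $p$, let $d=\min\{p,5\}$, and suppose that $\GS(\xi,1)>\ALG(\xi)$. There are $\ep_0,C>0$ and an algorithm that evaluates $H$ at no more than $CN^d$ points of the unit ball and outputs a unit vector $x$ with
\[
\Pr[H(x)\ge\ALG(\xi)+\ep_0]\to1 .
\]
The same holds with $CN^{d-1}$ evaluations of $\nabla H$ in place of the evaluations of $H$.
\end{theorem}

\subsection{Application: the oracle complexity of the threshold energy}
Define the \emph{cost of energy $E$} for a given oracle as the least number of calls with which some algorithm finds a point of energy at least $E$ with probability at least $1/2$. The pure model with $p\ge3$ satisfies the hypothesis of Theorem~\ref{thm:upper}, and the first phase of the algorithm in Section~\ref{sec:upper} reaches any energy below $E_\infty$ with boundedly many gradients. The two theorems therefore give the following.

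\begin{theorem}\label{thm:cost}
For every $p\ge3$ there is $\ep_0>0$ such that the following holds in the pure $p$-spin model. Every fixed energy $E<E_\infty$ costs $O(1)$ gradients. Every fixed energy $E\in(E_\infty,E_\infty+\ep_0)$ costs
\[
\begin{cases}
\Theta(N^{\min\{p,5\}}) & \text{linear queries, or values of $H$,}\\
\Theta(N^{\min\{p,5\}-1}) & \text{gradients.}
\end{cases}
\]
\end{theorem}

\section{Proof of Theorem \ref{thm:lower}}\label{sec:lower}
In this section $\xi(q)=q^p$ and $r=d-1$, so that $2\le r<p$. The letter $C$ denotes constants that depend only on $p$. We follow the posterior mean of the output as the queries are answered, cut its path into boundedly many steps, and bound the energy gained in each step.

\subsection{Sub-Gaussian posteriors}
Call a random vector $y$ \emph{$\sigma^2$-sub-Gaussian} if $\E e^{\ip\theta y}\le e^{\sigma^2|\theta|^2/2}$ for all $\theta$. Such a vector is centered and has covariance at most $\sigma^2I$.

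\begin{lemma}\label{lem:pin}
Let $x$ be a random vector in a closed Euclidean ball $B$, and let $\lambda>0$. There is a random vector $U\in B$, jointly distributed with $x$, such that $x-U$ is $\lambda^{-1}$-sub-Gaussian conditionally on $U$, and
\[
I(x;U)\le\frac\lambda2\,\E|U-\E x|^2 .
\]
In particular $U=\E[x\mid U]$.
\end{lemma}

\begin{proof}
For a probability measure $\nu$ on $B$ put $Z_\nu(x)=\int e^{-\lambda|x-u|^2/2}\nu(\mathrm du)$. By compactness some $\nu$ maximizes $\E\log Z_\nu(x)$. Differentiating in the direction of a point mass at $v\in B$ gives
\[
c(v):=\E\big[e^{-\lambda|x-v|^2/2}/Z_\nu(x)\big]\le1 .
\]
This extends to all $v$, because projecting $v$ onto $B$ decreases $|x-v|$. Since $\int c\dd\nu=1$, we have $c=1$ almost everywhere for $\nu$.

Given $x$, draw $U$ with density $e^{-\lambda|x-u|^2/2}/Z_\nu(x)$ with respect to $\nu$. Then $U$ has law $\nu$, and
\[
\E\big[e^{\ip\theta{x-u}-|\theta|^2/(2\lambda)}\mid U=u\big]=c(u+\theta/\lambda)\le1 .
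\]
Comparing $\nu$ with the point mass at $\E x$, we get
\[
I(x;U)=-\frac\lambda2\E|x-U|^2-\E\log Z_\nu(x)\le\frac\lambda2\big(\E|x-\E x|^2-\E|x-U|^2\big).
\]
The right side equals $\frac\lambda2\E|U-\E x|^2$, as $U=\E[x\mid U]$.
\end{proof}

The objective above is jointly continuous in $\nu$ and the law of $x$, so $\nu$ can be selected measurably as a function of that law. The next lemma is where the query budget enters.

\begin{lemma}\label{lem:blind}
There is $C_0=C_0(p)$ with the following property. Let $\tau,\lambda>0$, and let $y_1,\dots,y_p$ be random vectors in the unit ball of $\RR^N$, with any joint law. Suppose that for all $i$ in some set $I$ of $d$ indices,
\begin{equation}\label{eq:mgf}
\E e^{\ip\theta{y_i}}\le e^{\tau|\theta|+|\theta|^2/(2\lambda)}\qquad\text{for all }\theta .
\end{equation}
If $\Pi$ is a fixed orthogonal projection on $(\RR^N)^{\otimes p}$ of rank at most $k\le\tau^4(\tau^2\lambda)^d$, then
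\[
\Pr\big[\,|\Pi(y_1\otimes\dots\otimes y_p)|>C_0\tau\,\big]\le e^{-\tau^2\lambda}.
\]
\end{lemma}

\begin{proof}
Suppose that the event has larger probability, and condition on it; expectations below refer to the conditioned law. Apply Lemma~\ref{lem:pin} to $y=(y_1,\dots,y_p)$ with parameter $\lambda'=\tau^2\lambda$. This gives $U=(U_1,\dots,U_p)$ with $I(y;U)\le p\lambda'/2$. The relative entropy of the law of $y$ given $U$, with respect to the original law of $y$, therefore has mean at most $(1+p/2)\lambda'$. By \eqref{eq:mgf} and the Donsker--Varadhan inequality, it is at least $\frac\lambda2(|U_i|-\tau)_+^2$ for each $i\in I$. Hence $\E|U_i|\le C\tau$ for $i\in I$.

Put $e_i=y_i-U_i$, so that $|e_i|\le2$. Let $Y$ be the tensor obtained from $\bigotimes_iy_i$ by replacing $y_i$ with $e_i$ for each $i\in I$. Making the replacements one at a time shows that $\E|\bigotimes_iy_i-Y|\le C\tau$. Let primes denote a conditionally independent copy given $U$, and let $\Sigma=\E[YY^\top\mid U]$. Then
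\[
\E\big[|\Pi Y|^2\mid U\big]^2=(\tr\Pi\Sigma)^2\le k\tr\Sigma^2=k\,\E\big[\ip Y{Y'}^2\mid U\big]\le k\,\E\Big[\prod_{i\in I}\ip{e_i}{e_i'}^2\Bigm|U\Big].
\]
Given $U$ and $e_i'$, the overlap $\ip{e_i}{e_i'}$ is $4/\lambda'$-sub-Gaussian. By H\"older's inequality the right side is at most $Ck/(\lambda')^d\le C\tau^4$. Thus $\E|\Pi\bigotimes_iy_i|\le C\tau$, which contradicts the conditioning if $C_0$ is large enough.
\end{proof}

\subsection{The gain in one step}
Consider a path that has moved from $u$ to $u+v$ and now moves to $u+v+w$. Expand $(u+v+w)^{\otimes p}$ into $3^p$ tensor products, which we call \emph{words}, and let $n_v$ and $n_w$ count the letters $v$ and $w$ in a word. We write
\begin{equation}\label{eq:words}
(u+v+w)^{\otimes p}-(u+v)^{\otimes p}=D+O+F+R,
\end{equation}
where the four tensors, each a function of $(u,v,w)$, collect the following words:
\[
\begin{array}{lll}
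D: & n_w=1,\quad n_v+n_w\le r & \text{(old and linear),}\\
O: & n_w\ge2,\quad n_v+n_w\le r & \text{(old and nonlinear),}\\
F: & 1\le n_w\le r,\quad n_v+n_w>r & \text{(fresh),}\\
R: & n_w>r & \text{(remainder).}
\end{array}
\]
For a subspace $V\subset\RR^N$, let $J(V)$ be the span of all products $y_1\otimes\dots\otimes y_p$ with at least $p-r$ factors in $V$. If $u\in V$, then $D,O\in J(V)$ for all $v$ and $w$. A product with at least $d=r+1$ factors in $V^\perp$ is orthogonal to $J(V)$.

Let $\varphi_a$ be the Taylor polynomial of order $r$ of $\xi$ at $a$. For $0\le a\le b$ define
\[
\eta(a,b)=\xi'(b)-\varphi_a'(b),\qquad \zeta_{a,b}(s)=\eta(a,b)\,s+\sum_{i=2}^r\binom pi b^{p-i}s^i .
\]
Suppose that $u\perp v$, $|u|^2=a$ and $|u+v|^2=b$. For $w,w'$ orthogonal to $u$ and $v$, only words with the same pattern have nonzero inner product, and counting them gives
\begin{equation}\label{eq:cov}
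\ip{O(u,v,w)}{O(u,v,w')}+\ip{F(u,v,w)}{F(u,v,w')}=\zeta_{a,b}(\ip w{w'}).
\end{equation}
Finally, for $0\le a\le b\le c$ set
\[
\Lambda(b)=\int_0^b\sqrt{\xi''}=E_\infty b^{p/2},\qquad \rho(a,b)=\frac{\eta(a,b)}{2\sqrt{\xi''(b)}},\qquad \rho(0,0)=0,
\]
\[
\Gamma(a,b,c)=\Lambda(c)-\Lambda(b)+\rho(a,b)-\rho(b,c).
\]
Since $0\le\eta(a,b)\le\xi'(b)$, we have $0\le\rho(a,b)\le\Lambda(b)$. In particular $\rho$ and $\Gamma$ are continuous. The following inequality is the only place where we use $d\le5$.

\begin{proposition}\label{prop:step}
For all $0\le a\le b\le c$, we have $\GS(\zeta_{a,b},c-b)\le\Gamma(a,b,c)$.
\end{proposition}

An algorithm chooses $u$ and $v$ after looking at $G$, so we need a version that is uniform in them. Call $(u,v)$ \emph{admissible} if $u\perp v$ and $|u+v|\le2$. For such a pair, with $a,b$ as above, and for a subspace $W$, put
\begin{equation}\label{eq:M}
M(G,\tilde G;u,v,W)=\max_{w\perp W,\ |w|\le1}\left\{\frac{\ip G{O(u,v,w)}+\ip{\tilde G}{F(u,v,w)}}{\sqrt N}-\Gamma(a,b,b+|w|^2)\right\}.
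\end{equation}

\begin{proposition}\label{prop:uniform}
For every $\ep'>0$ there is $K$ such that the following holds for large $N$, with probability at least $1-2e^{-N}$ over $G$. For every admissible $(u,v)$ there is a subspace $W$ of dimension $K$ with
\[
\E_{\tilde G}M(G,\tilde G;u,v,W)\le\ep',
\]
where $\tilde G$ is an independent standard Gaussian tensor.
\end{proposition}

Both propositions are proved in Appendix~\ref{app:proofs}. We now deduce the theorem from them.

\subsection{Following the posterior mean}
Fix a small $\tau>0$, to be chosen in terms of $p$ and $\ep$ at the end. Set $L=\lceil\tau^{-3}\rceil+1$ and $\ep'=\tau/L$, and take $K$ from Proposition~\ref{prop:uniform}. The parameters $\lambda$ and $\delta$ are chosen in \eqref{eq:param} below.

Suppose that some algorithm with $k=\lfloor\delta N^d\rfloor$ queries succeeds with probability greater than $e^{-\delta N}$. After fixing its seed we may assume that it is deterministic, so that $x$ is a function of $G$. Let $\mathcal S=\{H(x)\ge E_\infty+\ep\}$.

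\paragraph{The exploration.}
We define a law $\PP$ under which $G$ is a standard Gaussian tensor conditioned on $\mathcal S$. At each time $t=0,1,\dots,k$ we do two things. First we reveal $\Pi_tG$, for an orthogonal projection $\Pi_t$ determined by the past, with $\Pi_0=0$. Then we apply Lemma~\ref{lem:pin}, with parameter $\lambda$, to the conditional law of $x$ given everything revealed so far. This yields a measure $\nu_t$ on the unit ball and a channel, and we reveal the output $U_t$ of that channel on input $x$. Let $\cF_t$ be generated by all that has been revealed up to and including $U_t$. Thus, under $\PP$,
\begin{equation}\label{eq:post}
U_t=\E[x\mid\cF_t],\qquad x-U_t\text{ is $\lambda^{-1}$-sub-Gaussian given }\cF_t .
\end{equation}

To specify the projections, define stopping times, points and subspaces by
\[
t_1=0,\qquad m_j=U_{t_j},\qquad t_{j+1}=\min\{t>t_j:|U_t-m_j|>\tau\}\wedge k,\qquad V_j=\spn(m_1,\dots,m_j).
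\]
When $t_j\le t<t_{j+1}$, we let $\Pi_{t+1}$ be the projection onto
\[
\spn(A_1,\dots,A_{t+1})+J(V_j).
\]
These subspaces increase, and $\Pi_{t+1}$ is $\cF_t$-measurable because $\cF_t$ contains the first $t$ answers. At the end $U_k=x$.

We also orthogonalize the path. With $V_0=\{0\}$ and $\bar m_0=0$, put
\[
z_j=P_{V_{j-1}^\perp}m_j,\qquad \bar m_j=z_1+\dots+z_j,\qquad q_j=|\bar m_j|^2 .
\]
The $z_j$ are pairwise orthogonal and $|z_j|\le1$. For $j\ge1$, let $D_j,O_j,F_j,R_j$ be the tensors in \eqref{eq:words} for $(u,v,w)=(\bar m_{j-1},z_j,z_{j+1})$.

\paragraph{The information cost.}
The vectors $U_t$ depend on future answers, so they bias the unrevealed part of $G$. To measure this bias, let $\QQ$ be the law of the same exploration when $G$ is unconditioned and each $U_t$ is drawn from $\nu_t$ with independent randomness. Here $\nu_t$ is the same function of the revealed data as under $\PP$, extended arbitrarily to $\PP$-null histories. Let $U_t^-=\E_\PP[x\mid\cF_{t-1},\Pi_tG]$, with $\cF_{-1}$ trivial. Under $\PP$ the sequence $U_0^-,U_0,U_1^-,U_1,\dots$ is a martingale in the unit ball. The chain rule and Lemma~\ref{lem:pin} give
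\begin{equation}\label{eq:KL}
\mathrm D(\PP\,\|\,\QQ)\le\delta N+\frac\lambda2\sum_{t=0}^k\E_\PP|U_t-U_t^-|^2\le\delta N+\frac\lambda2 .
\end{equation}
The bound does not grow with the number of times that Lemma~\ref{lem:pin} is applied.

\paragraph{Estimates under $\QQ$.}
Under $\QQ$ the exploration is an ordinary randomized adaptive measurement of a Gaussian vector. By induction on $t$, the tensor $(I-\Pi_t)G$ is standard Gaussian on the range of $I-\Pi_t$ given $\cF_t$. The same then holds at stopping times. Let $G'$ be a further independent standard Gaussian tensor, under both laws, and put
\[
\tilde G_j=(I-\Pi_{t_j})G+\Pi_{t_j}G' .
\]
Under $\QQ$, the tensor $\tilde G_j$ is standard Gaussian and independent of $\cF_{t_j}$.

Suppose that $t_j<k$ and $|\bar m_j|\le2$. The range of $\Pi_{t_j}$ contains $J(V_{j-1})$, so the functions $w\mapsto\ip G{D(\bar m_{j-1},z_j,w)}$ and $w\mapsto\ip G{O(\bar m_{j-1},z_j,w)}$ are $\cF_{t_j}$-measurable. Select measurably a $K$-dimensional subspace $W$ that minimizes $\E_{\tilde G}M(G,\tilde G;\bar m_{j-1},z_j,W)$. Let $W_j$ be spanned by $W$, by $V_j$, and by the vector representing the linear form $w\mapsto\ip G{D(\bar m_{j-1},z_j,w)}$. In all other cases put $W_j=V_j$. Then $W_j$ is $\cF_{t_j}$-measurable and has dimension at most $K+j+1$.

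Let $\mathcal G$ be the event that the following three statements hold.
\begin{enumerate}[(G1)]
\item The conclusions of Lemma~\ref{lem:adaptive} in Appendix~\ref{app:lemmas} hold for both $G$ and $G'$, with $s=2C_0\tau$.
\item $H(z_1)\le\ep'$.
\item For all $1\le j<L$ with $t_j<k$ and $|\bar m_j|\le2$,
\[
M(G,\tilde G_j;\bar m_{j-1},z_j,W_j)\le2\ep'\qquad\text{and}\qquad\ip{(I-\Pi_{t_{j+1}})G}{R_j}\le\ep'\sqrt N .
\]
\end{enumerate}
Each of these fails with exponentially small $\QQ$-probability. For (G1) this is Lemma~\ref{lem:adaptive}; for $G'$ we adjoin $\Pi_tG'$ to $\cF_t$. For (G2), the vector $z_1$ is independent of $G$. The first inequality in (G3) follows from Proposition~\ref{prop:uniform} and Gaussian concentration given $\cF_{t_j}$, since $M$ is $C/\sqrt N$-Lipschitz in $\tilde G$. The second is a Gaussian tail bound given $\cF_{t_{j+1}}$, since $R_j$ is $\cF_{t_{j+1}}$-measurable and $|R_j|\le C$. Hence $\QQ(\mathcal G^c)\le e^{-c_*N}$ for large $N$, where $c_*>0$ depends only on $p$ and $\tau$.

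We now choose
\begin{equation}\label{eq:param}
\lambda=\frac{c_*N}4,\qquad \delta=\min\Big\{\frac{c_*}8,\ \tau^4\Big(\frac{\tau^2c_*}4\Big)^d\Big\}.
\end{equation}
By \eqref{eq:KL} and the data processing inequality,
\begin{equation}\label{eq:transfer}
\PP(\mathcal G^c)\le\frac{\mathrm D(\PP\,\|\,\QQ)+\log2}{\log(1/\QQ(\mathcal G^c))}\le\frac14+o(1).
\end{equation}

\paragraph{Estimates under $\PP$.}
From now on, $o(1)$ terms tend to zero in $\PP$-probability. If $t_L<k$, then the first $L-1$ increments of the martingale $(m_j)$ are all longer than $\tau$. Their squared lengths have total expectation at most $1$, so
\begin{equation}\label{eq:stop}
\PP(m_L\ne x)\le\PP(t_L<k)\le\frac1{(L-1)\tau^2}\le\tau .
\end{equation}
By \eqref{eq:post} and Jensen's inequality, $m_{j+1}-m_j$ is $\lambda^{-1}$-sub-Gaussian given $\cF_{t_j}$. Its projection onto $W_j$ therefore has mean square at most $(K+j+1)/\lambda\to0$. Since $m_j\in V_j\subset W_j$, for each fixed $j\ge1$ we obtain
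\begin{equation}\label{eq:orth}
|z_{j+1}-(m_{j+1}-m_j)|=o(1),\qquad |\bar m_j-m_j|=o(1),\qquad |P_{W_j}z_{j+1}|=o(1).
\end{equation}
In particular, $|\bar m_j|\le2$ for all $j\le L$ with probability tending to one.

We claim that, also with probability tending to one, the following holds for all $1\le j<L$ with $t_j<k$. Every word $Y$ in the letters $\bar m_j,z_{j+1},z_{j+2}$ with at least $d$ letters from $\{z_{j+1},z_{j+2}\}$ satisfies
\begin{equation}\label{eq:unseen}
|\Pi_{t_{j+1}}(2^{-p}Y)|\le2C_0\tau .
\end{equation}
Indeed, fix $j$, a time $t<k$ and the pattern of the word. Condition on $\cF_t$, on the event that $t_j\le t<t_{j+1}$ and $|\bar m_j|\le2$. Let $\Pi$ be $\Pi_{t+1}$ minus the projection onto $J(V_j)$. This is an $\cF_t$-measurable projection of rank at most $k$. Both $m_{j+1}-U_t$ and $m_{j+2}-m_{j+1}$ are conditionally $\lambda^{-1}$-sub-Gaussian, and $|U_t-m_j|\le\tau$. Thus the three vectors
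\[
\tfrac12\bar m_j,\qquad\tfrac12(m_{j+1}-m_j),\qquad\tfrac12(m_{j+2}-m_{j+1})
\]
lie in the unit ball, and the last two satisfy \eqref{eq:mgf}. By Lemma~\ref{lem:blind} and \eqref{eq:param}, the corresponding word in these three vectors has $\Pi$-projection of norm at most $C_0\tau$, except with probability $e^{-\tau^2\lambda}$. There are at most $3^pLk$ choices of $j$, $t$ and the pattern, so with probability tending to one the bound holds for all of them. Take $t=t_{j+1}-1$, and use \eqref{eq:orth} to replace the increments by $z_{j+1}$ and $z_{j+2}$. As $Y\perp J(V_j)$, we have $\Pi Y=\Pi_{t_{j+1}}Y$. This proves \eqref{eq:unseen}.

\paragraph{Summing the steps.}
By \eqref{eq:transfer} and \eqref{eq:stop}, the events $\mathcal G$, $\{m_L=x\}$, $\{\max_{j\le L}|\bar m_j|\le2\}$ and \eqref{eq:unseen} hold together with $\PP$-probability at least $1/2$, for small $\tau$ and large $N$. We work on their intersection. For $1\le j<L$ with $t_j<k$, the decomposition \eqref{eq:words} gives
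\begin{align*}
\sqrt N\big(H(\bar m_{j+1})-H(\bar m_j)\big)
&=\ip G{D_j}+\ip G{O_j}+\ip{\tilde G_j}{F_j}\\
&\quad+\ip{(I-\Pi_{t_{j+1}})G}{R_j}\\
&\quad+\ip{\Pi_{t_j}(G-G')}{F_j}+\ip{\Pi_{t_{j+1}}G}{R_j}.
\end{align*}
We bound the three lines on the right after dividing by $\sqrt N$.

In the first line, (G1) and \eqref{eq:orth} allow us to replace $z_{j+1}$ by its projection onto $W_j^\perp$ at cost $o(1)$. The first term then vanishes, and (G3) bounds the other two by $\Gamma(q_{j-1},q_j,q_{j+1})+2\ep'+o(1)$. The second line is at most $\ep'$ by (G3).

In the third line, $R_j$ is a sum of words covered by \eqref{eq:unseen} with index $j$. If $j\ge2$, then $F_j$ is a sum of words covered by \eqref{eq:unseen} with index $j-1$, and if $j=1$, then $\Pi_{t_j}=0$. By (G1), each word contributes at most $C\sqrt\tau$. Each also contributes at most $C(|z_j|+|z_{j+1}|)^3$, by (G1) and multilinearity, because at least $d\ge3$ of its letters are $z_j$ or $z_{j+1}$. Taking a weighted geometric mean of these two bounds shows that the third line is at most $C\tau^{1/6}(|z_j|^2+|z_{j+1}|^2)$. Altogether,
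\[
H(\bar m_{j+1})-H(\bar m_j)\le\Gamma(q_{j-1},q_j,q_{j+1})+3\ep'+C\tau^{1/6}\big(|z_j|^2+|z_{j+1}|^2\big)+o(1).
\]
This also holds when $t_j=k$, for then $z_{j+1}=0$ and $\Gamma(q_{j-1},q_j,q_j)\ge0$.

The terms $\Gamma$ telescope:
\[
\sum_{j=1}^{L-1}\Gamma(q_{j-1},q_j,q_{j+1})=\Lambda(q_L)-\Lambda(q_1)+\rho(0,q_1)-\rho(q_{L-1},q_L)\le\Lambda(q_L).
\]
Moreover $\sum_{j\le L}|z_j|^2=q_L\le1+o(1)$, and $H(x)=H(\bar m_L)+o(1)$ by \eqref{eq:orth} and (G1). Adding (G2), we arrive at
\[
H(x)\le E_\infty+3\tau+C\tau^{1/6}+o(1)
\]
on an event of $\PP$-probability at least $1/2$. If $\tau$ is small enough in terms of $p$ and $\ep$, this contradicts $\PP(\mathcal S)=1$ for large $N$. \qed

\section{Proof of Theorem \ref{thm:upper}: one step of fifth order}\label{sec:upper}
If $(\xi'')^{-1/2}$ were concave on $(0,1)$, using it as $\ell$ in \eqref{eq:GS} would give $\GS(\xi,1)\le\ALG(\xi)$. So there is $a\in(0,1)$ at which $(\xi'')^{-1/2}$ has positive second derivative, and in particular $p\ge3$. Let $\Delta>0$ be small, and put $b=a+\Delta$ and $h=\Delta^4$. Let $T(s)$ be the Taylor polynomial of order $3$ of $s\mapsto\xi''(a+s)$ at $0$, and set
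\[
\eta=\int_0^\Delta\big(\xi''(a+s)-T(s)\big)\dd s=O(\Delta^5).
\]
Constants in this section depend only on $\xi$ and $a$, and $o(1)$ terms tend to zero in probability as $N\to\infty$.

We use a standard consequence of the orthogonality of words. If $V$ is a fixed subspace and $m\in V$, then the homogeneous parts $H_i(y)$ of $y\mapsto H(m+y)$ on $V^\perp$ are independent centered Gaussian fields, with
\begin{equation}\label{eq:parts}
\E H_i(y)H_i(y')=\frac{\xi^{(i)}(|m|^2)}{i!\,N}\ip y{y'}^i .
\end{equation}
The parts with $i\ge2$ are independent of the values and gradients of $H$ on $V$. By Gaussian conditioning, they keep this law given those data when $V$ is built one direction at a time, each direction being determined by the values and gradients on the preceding subspace.

The algorithm moves from the origin to the unit sphere in four phases.

\paragraph{Phase 1: gradient steps up to squared radius $a$.}
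This phase is a simple form of the incremental algorithms of \cite{Mon19,AMS21}. Fix a large integer $n$ and let $q_j=ja/n$. Put $m_0=0$, and let $m_1$ be a fixed vector with $|m_1|^2=q_1$. For $1\le j<n$ define
\[
V_j=\spn(m_1,\dots,m_j),\qquad g_j=P_{V_j^\perp}\nabla H(m_j),\qquad m_{j+1}=m_j+\sqrt{a/n}\;\frac{g_j}{|g_j|}.
\]
By construction $\nabla H(m_{j-1})\in V_j$. Applying \eqref{eq:parts} at $m_{j-1}$ shows that $g_j$ is conditionally a centered isotropic Gaussian vector in $V_j^\perp$, with variance $(\xi'(q_j)-\xi'(q_{j-1}))/N$ per coordinate. At $m_j$, the parts of degree at least $2$ are independent of the next step and contribute $o(1)$ to it. Hence $m=m_n$ satisfies $|m|^2=a$ and
\[
H(m)=\sum_{j=1}^{n-1}\sqrt{\tfrac an\big(\xi'(q_j)-\xi'(q_{j-1})\big)}+o(1).
\]
The sum tends to $\int_0^a\sqrt{\xi''}$ as $n\to\infty$. This computation is valid for $a=1$ as well, which gives the first assertion of Theorem~\ref{thm:cost}.

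\paragraph{Phase 2: exhaustive search.}
Let $V=\spn(m_1,\dots,m_n,\nabla H(m))$, and let $H_i$ be the homogeneous parts at $m$ on $V^\perp$. Then $H_1=0$. Choose $w\in V^\perp$ with $|w|^2=\Delta$ to maximize $H_2+\dots+H_5$, and move to $m'=m+w$. The parts of degree at least $6$ are independent of $w$ and contribute $o(1)$. By \eqref{eq:GS}, the gain converges to
\[
\frac12\inf_\ell\int_0^\Delta\Big(T\ell+\frac1\ell\Big)=\int_0^\Delta\sqrt T+\frac12\inf_\ell\int_0^\Delta\frac{T\psi^2}\ell,\qquad \psi=T^{-1/2}-\ell .
\]
For small $\Delta$ we have $(T^{-1/2})''\ge c_1>0$ on $[0,\Delta]$. Since $\ell$ is concave,
\[
\psi(s)-2\psi(s+\Delta/3)+\psi(s+2\Delta/3)\ge c_1\Delta^2/9\qquad(0\le s\le\Delta/3).
\]
Thus $|\psi|\ge c_1\Delta^2/36$ on a set of measure at least $\Delta/3$. On that set, $T\psi^2/\ell\ge T\psi^2/(T^{-1/2}+|\psi|)$ is at least a positive constant times $\Delta^4$. Therefore, for some $c_2>0$,
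\begin{equation}\label{eq:phase2}
H(m')-H(m)\ge\int_0^\Delta\sqrt T+c_2\Delta^5-o(1)\ge\int_a^b\sqrt{\xi''}-\frac\eta{2\sqrt{\xi''(a)}}+c_2\Delta^5-o(1).
\end{equation}
The last step uses $\xi''(a+s)\ge T(s)\ge\xi''(a)$. The loss in \eqref{eq:phase2} may exceed the gain, but the next phase recovers it.

\paragraph{Phase 3: using the new gradient.}
Let $W=V+\spn(w)$, let $g=P_{W^\perp}\nabla H(m')$, and let $A$ be the compression of $\nabla^2H(m')$ to $W^\perp$. Move to $m''=m'+y$, where $y\in W^\perp$ maximizes $\ip gy+\frac12\ip y{Ay}$ subject to $|y|^2=h$. We claim that this maximum is at least
\begin{equation}\label{eq:quad}
\sqrt{h\eta+h^2\xi''(b)}-o(1).
\end{equation}
By Lemma~\ref{lem:hessian}, the matrix $\hat A=A/\sqrt{\xi''(b)}$ has bounded norm, and its spectral distribution tends to the semicircle law on $[-2,2]$. If $\eta=0$, a top eigenvector with the appropriate sign gives \eqref{eq:quad}.

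Suppose that $\eta>0$. Since $w$ is a critical point of $H_2+\dots+H_5$ on its sphere, only the parts of degree at least $6$ contribute to $g$. Apply \eqref{eq:parts} to their sum at the point $w$. It shows that, conditionally on the earlier data, $g$ is isotropic Gaussian in $W^\perp$ with variance $\eta/N$ per coordinate, and is independent of $A$. Let $\pi_i$ be the orthonormal polynomials of the semicircle law, which satisfy $s\pi_i(s)=\pi_{i-1}(s)+\pi_{i+1}(s)$. The vectors $e_i=\pi_i(\hat A)g/\sqrt\eta$ then obey
\[
\ip{e_i}{e_j}\to\mathbf 1\{i=j\},\qquad\ip{e_i}{\hat Ae_j}\to\mathbf 1\{|i-j|=1\}.
\]
For $\theta\in(0,1)$, take $y$ proportional to a long finite partial sum of $\sum_{i\ge0}\theta^ie_i$. Its value can be made arbitrarily close to $\sqrt{h\eta(1-\theta^2)}+h\theta\sqrt{\xi''(b)}$, and optimizing over $\theta$ gives \eqref{eq:quad}.

By Lemma~\ref{lem:hessian}, the third-order Taylor remainder in this step is $O(h^{3/2})$. The quantities $h^{3/2}$, $h^2$, $\eta^2/h$ and $\eta\Delta$ are all $O(\Delta^6)$, so expanding \eqref{eq:quad} yields
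\begin{equation}\label{eq:phase3}
H(m'')-H(m')\ge\int_b^{b+h}\sqrt{\xi''}+\frac\eta{2\sqrt{\xi''(a)}}-O(\Delta^6)-o(1).
\end{equation}

\paragraph{Phase 4: Hessian ascent.}
We finish with the algorithm of \cite{Sub21}, in $n$ steps of squared length $h'=(1-b-h)/n$. From the current point $u$, move along a top eigenvector of the compression of $\nabla^2H(u)$ to $\{u,\nabla H(u)\}^\perp$. By Lemma~\ref{lem:hessian}, the step gains at least $h'\sqrt{\xi''(|u|^2)}-O((h')^{3/2})-o(1)$. The last point $x$ is a unit vector, and the sum of these lower bounds tends to $\int_{b+h}^1\sqrt{\xi''}$ as $n\to\infty$.

\medskip
Choose $n$ so large that the discretization errors in Phases 1 and 4 are at most $\Delta^6$. The terms containing $\eta$ in \eqref{eq:phase2} and \eqref{eq:phase3} cancel, and we obtain
\[
H(x)\ge\ALG(\xi)+c_2\Delta^5-O(\Delta^6)-o(1).
\]
For small $\Delta$ this proves the energy bound, with $\ep_0=c_2\Delta^5/2$.

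It remains to count evaluations. The algorithm uses only derivatives of orders $1$ to $d$ at boundedly many interior points $u$ of the ball. For any $v$, the values of $H(u+sv)$ at $p+1$ small values of $s$ determine this polynomial in $s$. They therefore determine the value at $v$ of the order-$d$ Taylor polynomial of $H(u+\cdot)$. That polynomial is determined by its values at $\binom{N+d}d=O(N^d)$ fixed points. The same argument applied to $\nabla H$, with order $d-1$, uses $O(N^{d-1})$ gradients. \qed

\section{Conclusion}
The threshold energy of the pure spherical model is a barrier for all algorithms, stable or not, until they have made order $N^{\min\{p,5\}}$ measurements, and at that order the barrier can be crossed. In particular, no argument that only counts queries can show that passing the threshold takes more than order $N^4$ gradient evaluations.

Several questions remain. For mixed models the exponent is at most $5$ by Theorem~\ref{thm:upper}, but the comparison in Proposition~\ref{prop:step} depends on $\xi$, and we have carried it out only for pure models. We have not tried to find how the constant $\delta$ in Theorem~\ref{thm:lower} should depend on $\ep$. It would also be interesting to know whether the exponent changes when queries can be made in quantum superposition.

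\newpage
\appendix

\section{Omitted proofs}\label{app:proofs}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
If $b=0$ or $c=b$, the left side is zero and the right side is nonnegative. Assume then that $0<b<c$. Put $n=p-2$ and substitute $q=b(1+2\sigma/n)$, so that $q\in[b,c]$ corresponds to $\sigma$ in an interval $[0,\Delta]$. Then
\[
\xi''(q)=\xi''(b)f(\sigma)^2,\qquad\zeta_{a,b}''(q-b)=\varphi_b''(q)=\xi''(b)T(\sigma),\qquad f(\sigma)=(1+2\sigma/n)^{n/2},
\]
where $T$ is the Taylor polynomial of order $r-2$ of $f^2$ at $0$. Write $\av$ for the average over $[0,\Delta]$. It suffices to find a positive, nonincreasing, affine $\ell$ with
\begin{equation}\label{eq:goal}
\ell(0)\le1,\qquad\av\Big(T\ell+\frac1\ell\Big)\le\av\Big(2f-\frac{f^2-T}{f(\Delta)}\Big).
\end{equation}
Indeed, use $\ell/\sqrt{\xi''(b)}$ as the test function in \eqref{eq:GS}. The first term there contributes at most $\rho(a,b)$. The integral contributes at most $\Lambda(c)-\Lambda(b)-\rho(b,c)$, because $\eta(b,c)=\int_b^c(\xi''-\varphi_b'')$.

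\paragraph{Case 1: $p=3$.}
Here $T=1$, and we take $\ell=1$. Pointwise, $2f-(f^2-1)/f(\Delta)\ge f+1/f\ge2$.

\paragraph{The test function for $p\ge4$.}
Now $T=1+2\sigma+\kappa\sigma^2$, where $\kappa=0$ for $p=4$ and $\kappa=2(n-1)/n\in[4/3,2)$ for $p\ge5$. Define
\[
\alpha=\av\big((1-\tfrac\sigma\Delta)T\big)=\frac12+\frac\Delta3+\frac{\kappa\Delta^2}{12},\qquad
\beta=\av\big(\tfrac\sigma\Delta T\big)=\frac12+\frac{2\Delta}3+\frac{\kappa\Delta^2}4,
\]
and put $\bar T=\av T=\alpha+\beta$ and $t=\sqrt{\beta/\alpha}>1$. Let $\ell$ be affine with
\[
\ell(0)=t^{3/2}\,\bar T^{-1/2},\qquad\ell(\Delta)=t^{-3/2}\,\bar T^{-1/2}.
\]
Comparing coefficients and using $\kappa\le2$ gives $2\beta\le(2\alpha)^2$, that is, $t^2\le2\alpha$. Hence $\bar T=\alpha(1+t^2)\ge2\alpha t\ge t^3$, and $\ell(0)\le1$.

For $s\ge0$ we have $3s\le2\sinh s+\tanh s$, since $2\cosh s+\cosh^{-2}s\ge3$. With $s=\log t$ this becomes
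\[
\frac{\log t^3}{t^3-1}\le\frac{1+t}{t(1+t^2)} .
\]
Consequently
\[
\av(1/\ell)=\sqrt{\bar T}\;\frac{t^{3/2}\log t^3}{t^3-1}\le\sqrt{\bar T}\;\frac{\sqrt t\,(1+t)}{1+t^2}=\av(T\ell).
\]
Let $e=(\beta-\alpha)/\bar T$ and $g=2t/(1+t^2)=\sqrt{1-e^2}$. Then $\av(T\ell)^2=\bar T(g+g^2)/2\le\bar T(1-3e^2/4)$, so
\begin{equation}\label{eq:S}
\av\Big(T\ell+\frac1\ell\Big)\le2S,\qquad\text{where}\quad S^2=\bar T-\frac{3(\beta-\alpha)^2}{4\bar T}.
\end{equation}

\paragraph{Case 2: $p=4$.}
Here $f=1+\sigma$. With $v=\Delta^2/(12(1+\Delta))$ we have $S^2=1+\Delta-v$, and the right side of \eqref{eq:goal} is $2(1+\Delta/2-2v)>0$. The claim follows from
\[
(1+\Delta/2-2v)^2-S^2=v\Delta+4v^2\ge0 .
\]

\paragraph{Case 3: $p\ge5$.}
We compare both sides of \eqref{eq:goal} with $2\av u$, where $u=\sqrt T$. We have $u''=(\kappa-1)/u^3>0$, so $u'\ge1$ and
\[
u''''=3(\kappa-1)\,\frac{4(u')^2-(\kappa-1)/u^2}{u^5}\ge0 .
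\]
Let $u_\pm=u(\frac\Delta2\pm\frac\Delta{2\sqrt3})$ be the values at the nodes of the two-point Gauss rule, and write $u_\pm=\mu\pm h$. As $u''''\ge0$ and $u$ is convex,
\[
\av u\ge\mu\ge u(\Delta/2).
\]
The rule is exact for cubics, so $\bar T=\mu^2+h^2$ and $\beta-\alpha=2\mu h/\sqrt3$. Thus $S^2=\mu^2+h^4/(\mu^2+h^2)$. Put $y=1+\kappa\Delta/2$. Then $\beta-\alpha=\Delta y/3$, so $h=\Delta y/(2\sqrt3\,\mu)$ and
\begin{equation}\label{eq:excess}
2S\le2\mu+\frac{h^4}{\mu^3}\le2\av u+\frac{\Delta^4y^4}{144\,\mu^7}.
\end{equation}

For the other side, let $P=T+\kappa^2\sigma^3/6$. The cubic coefficient of $f^2$ is $\frac43(n-1)(n-2)/n^2$, which is at least $\kappa^2/6$ because $n\ge3$. Hence $T\le P\le f^2$. The function $s\mapsto2s-(s^2-T)/f(\Delta)$ increases for $s\le f(\Delta)$, and $2\sqrt P-2u\ge(P-T)/\sqrt P$. Therefore, pointwise,
\[
2f-\frac{f^2-T}{f(\Delta)}\ge2\sqrt P-\frac{P-T}{\sqrt{P(\Delta)}}\ge2u+\frac{\kappa^2\sigma^3}6\Big(P(\sigma)^{-1/2}-P(\Delta)^{-1/2}\Big).
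\]
We have $P'=2(1+\kappa\sigma/2)^2$, and $P\le(1+\kappa\sigma/2)^3$ because $\kappa\ge4/3$. As $\kappa\le2$, it follows that $2PP''\le3(P')^2$, so $P^{-1/2}$ is convex. Its tangent at $\Delta$ gives
\[
P(\sigma)^{-1/2}-P(\Delta)^{-1/2}\ge(\Delta-\sigma)\,y^2P(\Delta)^{-3/2}.
\]
Since $\av(\sigma^3(\Delta-\sigma))=\Delta^4/20$, we conclude that
\begin{equation}\label{eq:deficit}
\av\Big(2f-\frac{f^2-T}{f(\Delta)}\Big)\ge2\av u+\frac{\kappa^2\Delta^4y^2}{120\,P(\Delta)^{3/2}}.
\end{equation}

It remains to compare the last terms of \eqref{eq:excess} and \eqref{eq:deficit}. Put $X=y^2+\kappa-1\ge y^2+\frac13$. Then
\[
\mu^2\ge T(\Delta/2)=\frac X\kappa,\qquad P(\Delta)=\frac4{3\kappa}\Big(y^3+\frac{3\kappa}4-1\Big)\le\frac{4yX}{3\kappa},\qquad X^4\ge y^8+y^6\ge2y^7 .
\]
The square of the ratio of the two terms is therefore
\[
\Big(\frac56\Big)^2\frac{y^4P(\Delta)^3}{\kappa^4\mu^{14}}\le\Big(\frac56\Big)^2\Big(\frac43\Big)^3\frac{y^7}{X^4}\le\frac{200}{243}<1 .
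\]
Together with \eqref{eq:S}, this proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:uniform}]
Write $\|G\|$ for the maximum of $\ip G{y_1\otimes\dots\otimes y_p}$ over unit vectors. By Lemma~\ref{lem:adaptive}, $\|G\|\le C\sqrt N$ with probability at least $1-e^{-N}$, and Gaussian concentration then gives $\E\|\tilde G\|\le C\sqrt N$. On the event $\|G\|\le C\sqrt N$, the function $\E_{\tilde G}M$ has a modulus of continuity in $(u,v)$ that does not depend on $N$ or $W$. It is therefore enough to obtain the bound $\ep'/2$ on a sufficiently fine net of admissible pairs. We may choose the net with at most $e^{C'N}$ elements and with $|u|,|v|$ in a fixed finite set, where $C'$ and this set depend only on $p$ and $\ep'$.

Fix $(u,v)$ in the net, and let $X(w;\tilde G)$ be the expression in braces in \eqref{eq:M}. By \eqref{eq:cov}, \eqref{eq:GS} and Proposition~\ref{prop:step}, its maximum over the vectors $w\perp u,v$ of any fixed length converges in $L^1$ to a nonpositive number. Discretizing the length, and using the bounds on $\E\|G\|$ and $\E\|\tilde G\|$ and the continuity of $\Gamma$, we get
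\begin{equation}\label{eq:meanM}
\E M(G,\tilde G;u,v,\spn(u,v))\le o(1).
\end{equation}
The left side depends only on $|u|$ and $|v|$, so the bound is uniform over the net.

Let $\tilde G^1,\dots,\tilde G^n$ be independent copies of $\tilde G$, and define
\[
\Phi(G)=\E_{\tilde G^1,\dots,\tilde G^n}\max_{w_1,\dots,w_n}\frac1n\sum_{i=1}^nX(w_i;\tilde G^i),
\]
where the $w_i$ lie in the unit ball and are orthogonal to $u$, to $v$ and to each other. By \eqref{eq:meanM}, $\E\Phi\le o(1)$. The tensors $O(u,v,w_i)$ are pairwise orthogonal and have norm at most $C$, so $\Phi$ is $C/\sqrt{nN}$-Lipschitz. Hence, for large $N$,
\[
\Pr[\Phi(G)>\ep'/2]\le\exp\big(-(\ep')^2nN/C\big).
\]
If $n$ is large enough in terms of $p$ and $\ep'$, then with probability at least $1-e^{-N}$ we have $\Phi(G)\le\ep'/2$ for every pair in the net.

Take $K=n+1$, and suppose that $\E_{\tilde G}M(G,\tilde G;u,v,W)>\ep'/2$ for every $W$ of dimension $K$. The same is then true in smaller dimensions. Choose $w_1,w_2,\dots$ in turn, letting $w_i$ maximize $X(\cdot\,;\tilde G^i)$ among the vectors of the unit ball that are orthogonal to $u,v,w_1,\dots,w_{i-1}$. Since $\tilde G^i$ is independent of the earlier choices, each term has mean greater than $\ep'/2$. This gives $\Phi(G)>\ep'/2$, a contradiction.
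\end{proof}

\section{Additional lemmas}\label{app:lemmas}

\begin{lemma}\label{lem:adaptive}
Let $G\in(\RR^N)^{\otimes p}$ be standard Gaussian, let $(\cF_t)$ be a filtration, and let $0=\Pi_0\le\Pi_1\le\dots\le\Pi_k$ be orthogonal projections. Assume that $\Pi_t$ is $\cF_{t-1}$-measurable, that $\Pi_tG$ is $\cF_t$-measurable, and that $(I-\Pi_t)G$ is standard Gaussian on the range of $I-\Pi_t$ given $\cF_t$. Fix $s\in(0,1)$. With probability at least $1-e^{-N}$, for all $t$ and all $Y=y_1\otimes\dots\otimes y_p$ with $|y_i|\le1$,
\[
|\ip GY|+|\ip{\Pi_tG}Y|\le C\sqrt N,\qquad\text{and}\qquad|\ip{\Pi_tG}Y|\le C\sqrt{sN}\quad\text{if }|\Pi_tY|\le s .
\]
The constant $C$ depends only on $p$.
\end{lemma}

\begin{proof}
Append $\Pi_{k+1}=I$. For fixed $Y$ and $\theta\in\RR$, the process $\exp(\theta\ip{\Pi_tG}Y-\theta^2|\Pi_tY|^2/2)$ is a martingale. The maximal inequality gives
\[
\Pr\big[\exists t:\ |\ip{\Pi_tG}Y|>a\sqrt N,\ |\Pi_tY|\le\sigma\big]\le2e^{-a^2N/(2\sigma^2)} .
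\]
First take $\sigma=1$ and $a$ a large constant, and take a union bound over factors $y_i$ in a $\frac1{2p}$-net of the ball. By multilinearity, the supremum over the ball is at most twice the maximum over the net. This proves the first bound.

Next take factors in an $s$-net, which gives at most $(3/s)^{pN}$ products, and take $\sigma=(p+1)s$ and $a=C\sqrt s$. The union bound succeeds for large $C$ because $\log(3/s)\le3/s$. Rounding the factors of $Y$ to this net changes $|\Pi_tY|$ by at most $ps$. By the first bound, it changes $\ip{\Pi_tG}Y$ by at most $Cs\sqrt N$. This proves the second bound.
\end{proof}

The next lemma is essentially contained in \cite{Sub21}; we include the short argument.

\begin{lemma}\label{lem:hessian}
For any $\xi$, with probability tending to one, the derivatives of $H$ of orders $1,2,3$ have operator norm at most $C(\xi)$ on the unit ball. Moreover, fix $K$. Uniformly over $|u|\le1$ and over subspaces of codimension at most $K$, the spectral distribution of the compression of $\nabla^2H(u)$ is within $o(1)$, in bounded Lipschitz distance, of the semicircle law of radius $2\sqrt{\xi''(|u|^2)}$.
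\end{lemma}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:adaptive} applied to each $G^{(i)}$. For fixed $u$, \eqref{eq:parts} shows that the compression of $\nabla^2H(u)$ to $u^\perp$ is a GOE matrix with off-diagonal variance $\xi''(|u|^2)/N$. Let $\phi$ be a bounded $1$-Lipschitz function. Then $N^{-1}\tr\phi(\nabla^2H(u))$ is an $O(1/N)$-Lipschitz function of the disorder, and its mean converges to the semicircle value by Wigner's theorem and interlacing. A deviation of fixed size thus has probability $e^{-\Omega(N^2)}$. Take a union bound over a net of $e^{O(N)}$ points $u$ and over finitely many $\phi$, and extend to all $u$ by the bound on third derivatives. Interlacing gives the statement for compressions.
\end{proof}

\end{document}
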